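\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ball}{\mathbb B}
\newcommand{\G}{\mathcal G}
\newcommand{\An}{\mathcal C}
\newcommand{\Alg}{\mathcal A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\title{A Balian--Low theorem without regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a Balian--Low theorem for arbitrary windows $g\in L^2(\R^d)$ and arbitrary sets $\Lambda\subset\R^{2d}$, in which stability takes the place of regularity. If the Gabor system $\G(g,\Lambda)$ remains a frame with bounds $A,B$ whenever each point of $\Lambda$ is moved by at most $\varepsilon\leq1$, then the lower density of $\Lambda$ is at least $1+e^{-CB/A}\varepsilon^2$. The power of $\varepsilon$ is sharp, and a dual statement holds for Riesz sequences. It follows that no Gabor Riesz basis obeys an analogue of Kadec's theorem. Moreover, an arbitrarily small random perturbation of a set of density one almost surely carries no Gabor frame, whatever the window.
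\end{abstract}
\maketitle

\section{Introduction}\label{intro}
For $z=(x,\xi)\in\R^{2d}$, let $\rho(z)$ be the time-frequency shift
\[\rho(z)f(t)=e^{2\pi i\xi\cdot(t-x/2)}f(t-x),\qquad f\in L^2(\R^d).\]
A window $g\in L^2(\R^d)$ and a countable family of points $\Lambda\subset\R^{2d}$, with repetitions allowed, generate the \emph{Gabor system}
\[\G(g,\Lambda)=\{\rho(\lambda)g\}_{\lambda\in\Lambda}.\]
For $0<A\leq B$, we call this system an \emph{$(A,B)$-frame} if
\[A\|f\|^2\leq\sum_\lambda|\ip{f}{\rho(\lambda)g}|^2\leq B\|f\|^2\qquad(f\in L^2(\R^d)),\]
and an \emph{$(A,B)$-Riesz sequence} if
\[A\|c\|^2\leq\Big\|\sum_\lambda c_\lambda\rho(\lambda)g\Big\|^2\leq B\|c\|^2\qquad(c\in\ell^2(\Lambda)).\]
A \emph{Riesz basis} is a system with both properties. The lower Beurling density of $\Lambda$ is
\[D^-(\Lambda)=\liminf_{R\to\infty}\,\inf_z\frac{\#(\Lambda\cap\Ball(z,R))}{|\Ball(z,R)|},\]
where $\Ball(z,R)$ is an open ball; the upper density $D^+(\Lambda)$ is defined with $\limsup$ and $\sup$. By the density theorem, frames have $D^-(\Lambda)\geq1$ and Riesz sequences have $D^+(\Lambda)\leq1$; see \cite{rs}, \cite{cdh} and the survey \cite{heil}.

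Theorems of Balian--Low type say that a good window cannot work at density one. The classical result of Balian, Low, Coifman and Semmes (see \cite{daub}) is the case $p=2$ of the following theorem of Gautam \cite{gautam}.

\begin{theorem}\label{gautamthm}
Let $1<p<\infty$ and $\frac1p+\frac1{p'}=1$. No window with $g\in H^{p/2}(\R)$ and $\hat g\in H^{p'/2}(\R)$ generates a frame on $\Z^2$.
\end{theorem}

Nitzan and Olsen \cite{no} later gave a quantitative form of this theorem. Caragea and Pfander \cite{cp} have determined the attainable regularity on all symplectically rational lattices in all dimensions. For general sets, the basic result is due to Ascensi, Feichtinger and Kaiblinger \cite{afk}; see also \cite{gor} and \cite{lmz}. It concerns Feichtinger's algebra $M^1$, the space of windows whose short-time Fourier transform is integrable.

\begin{theorem}\label{afkthm}
Let $g\in M^1(\R^d)$. If $\G(g,\Lambda)$ is a frame, then $D^-(\Lambda)>1$. If it is a Riesz sequence, then $D^+(\Lambda)<1$.
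\end{theorem}

All of these results leave rough windows untouched, and rough Gabor bases are plentiful: every lattice of density one carries a Gabor orthonormal basis \cite{bekka}. One may ask whether such a basis can at least be robust. The exponentials $e^{2\pi int}$ remain a Riesz basis of $L^2[0,1]$ when the frequencies are moved by at most $\varepsilon<1/4$; this is Kadec's theorem \cite{kadec}. Is there any Gabor basis that tolerates small errors in both time and frequency?

For $K\subset\R^{2d}$, a \emph{$K$-perturbation} of $\Lambda$ is a family
\[\Lambda^\omega=\{\lambda+\omega_\lambda\}_{\lambda\in\Lambda},\qquad\omega_\lambda\in K.\]
Bounded perturbations do not change $D^\pm$, so the density theorem says nothing about the question. Write
\[\sigma\big((x,\xi),(y,\eta)\big)=\xi\cdot y-x\cdot\eta,\qquad K(u,v)=\{su+tv:0\leq s,t\leq1\}\]
for the symplectic form and for the parallelogram spanned by $u,v\in\R^{2d}$. Our main theorem bounds the symplectic area of the tolerated errors by the distance from the critical density.

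\begin{theorem}\label{mainthm}
There is an absolute constant $C$ such that the following hold for all $g\in L^2(\R^d)$, all $\Lambda$ and all $u,v\in\R^{2d}$.
\begin{enumerate}
\item If $\G(g,\Lambda^\omega)$ is an $(A,B)$-frame for every $K(u,v)$-perturbation, then
\begin{equation}\label{gap1}
D^-(\Lambda)\geq1+e^{-CB/A}\min\{1,|\sigma(u,v)|\}.
\end{equation}
\item If $\G(g,\Lambda^\omega)$ is an $(A,B)$-Riesz sequence for every $K(u,v)$-perturbation, then
\begin{equation}\label{gap2}
D^+(\Lambda)\leq1-e^{-CB/A}\min\{1,|\sigma(u,v)|\}.
\end{equation}
\end{enumerate}
\end{theorem}

Thus tolerating timing errors $\Delta t$ and frequency errors $\Delta\xi$ costs a redundancy of order $\Delta t\,\Delta\xi$, with a constant that does not depend on the window. This order is sharp (Proposition \ref{sharp}). Frames and Riesz sequences with windows in $M^1$ are stable under uniformly small perturbations \cite{fs}, \cite{gor}, so Theorem \ref{mainthm} contains Theorem \ref{afkthm}. Stable windows need not even be continuous; see Remark (1) below.

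The perturbation that causes the failure can be chosen at random, before the window is known.

\begin{theorem}\label{randomthm}
Let $\Lambda$ be arbitrary and $\sigma(u,v)\neq0$. Let the $\omega_\lambda$ be independent, with a common compactly supported law whose support contains $K(u,v)$. Almost surely, for all $g\in L^2(\R^d)$ and all $A,B$ simultaneously, \eqref{gap1} holds if $\G(g,\Lambda^\omega)$ is an $(A,B)$-frame, and \eqref{gap2} holds if it is an $(A,B)$-Riesz sequence.

In particular, almost surely $\Lambda^\omega$ carries no Gabor Riesz basis. If $D^-(\Lambda)\leq1$, it almost surely carries no Gabor frame.
\end{theorem}

This gives a complete answer to the question about Kadec's theorem. No uniformity of the bounds is assumed here.

\begin{cor}\label{kadeccor}
Let $W\subset\R^{2d}$ be a linear subspace. There is a Gabor Riesz basis that remains a Riesz basis under all sufficiently small $W$-perturbations if and only if $\sigma$ vanishes on $W\times W$.
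\end{cor}

In the plane, Theorem \ref{randomthm} also decides which perturbed sets carry a Gabor frame at all. For uniformly discrete $\Lambda\subset\R^2$, the Gaussian generates a frame exactly when $D^-(\Lambda)>1$, and a Riesz sequence exactly when $D^+(\Lambda)<1$ \cite{lyu}, \cite{seip}, \cite{sw}. So after a random perturbation, every set on which some window works is a set on which the Gaussian works.

\begin{cor}\label{gausscor}
Let the points of $\Lambda\subset\R^2$ be more than $3\varepsilon$ apart, and let the $\omega_\lambda$ be independent and uniform in $\Ball(0,\varepsilon)$. Almost surely, the following are equivalent:
\begin{enumerate}
\item some $g\in L^2(\R)$ generates a frame on $\Lambda^\omega$;
\item the Gaussian generates a frame on $\Lambda^\omega$;
\item $D^-(\Lambda)>1$.
\end{enumerate}
The same holds for Riesz sequences, with the condition $D^+(\Lambda)<1$.
\end{cor}

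We now describe the proof in relation to earlier arguments. The proof of Theorem \ref{gautamthm} rests on two facts. The Zak transform is quasi-periodic, which forces it to wind around zero, and the regularity of $g$ places it in VMO, where winding numbers make sense. The proof of Theorem \ref{afkthm} uses regularity to show that frames survive a small dilation of $\Lambda$, which changes the density. We have no Zak transform and no regularity. In fact, translating all of $\Lambda$ need not move the analysis operator continuously in norm.

The idea is to translate $\Lambda$ in installments. By the Marcus--Spielman--Srivastava solution of the Kadison--Singer problem \cite{mss}, $\Lambda$ splits into a bounded number of classes such that moving one class changes the analysis operator only slightly. Stability guarantees that the intermediate configurations are frames. Moving the classes one at a time, in two directions, produces a Lipschitz operator-valued function on the unit square. It obeys quasi-periodicity relations like those of the Zak transform, and it is bounded below. We then compute its winding number in two ways.

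The winding number is the logarithmic determinant of de la Harpe and Skandalis \cite{hs}, taken with respect to a trace per unit volume. Such traces and the accompanying curvature formula are familiar from the quantum Hall effect \cite{bes}. They also underlie the density theory of \cite{rs} and \cite{bchl}, and Luef \cite{luef} has interpreted the lattice Balian--Low theorem in terms of curvature. We prove what we need about them below.

Throughout, $\kappa=B/A\geq1$, and ``$X\lesssim_dY$'' means $X\leq cY$ with $c$ depending only on $d$.

\section{Background and preliminaries: Weak limits and the trace per unit volume}\label{background}
We use the following standard facts, for which see \cite{fol}. The operators $\rho(z)$ are unitary and strongly continuous in $z$, and
\[\rho(z)\rho(w)=e^{\pi i\sigma(z,w)}\rho(z+w)=e^{2\pi i\sigma(z,w)}\rho(w)\rho(z).\]
With $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$, one has
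\begin{equation}\label{repro}
\ip fh=\int_{\R^{2d}}\ip{f}{\rho(z)\varphi}\ip{\rho(z)\varphi}{h}\,dz.
\end{equation}

For $h\in L^2(\R^d)$, the \emph{analysis operator} is $\An_hf=(\ip{f}{\rho(\lambda)h})_{\lambda\in\Lambda}$. It is conjugate-linear in $h$. If $M_w$ denotes multiplication by $e^{-2\pi i\sigma(\lambda,w)}$ on $\ell^2(\Lambda)$, then
\begin{equation}\label{cov}
\An_{\rho(w)h}=M_w\An_h\rho(w)^*.
\end{equation}
A \emph{Bessel bound} for a system is an upper bound for the squared norm of its analysis operator. Both frames and Riesz sequences with constants $(A,B)$ have Bessel bound $B$. Frame and Riesz bounds are unchanged if $\Lambda$ is translated, or if the vectors are multiplied by unimodular constants.

We say that $\Lambda$ is \emph{$N$-separated} if each unit ball contains at most $N$ of its points. If $g\neq0$ and $\G(g,\Lambda)$ has Bessel bound $B$, then $\Lambda$ is $N$-separated for some $N=N(g,B)$. Indeed, $|\ip{\rho(z)g}{\rho(\lambda)g}|\geq\|g\|^2/2$ when $|\lambda-z|$ is small, and we may test the Bessel bound on $\rho(z)g$.

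\begin{lemma}\label{tails}
Let $f$ be a Schwartz function and $h\in L^2(\R^d)$. Then
\[\sum_{\lambda\in\Lambda,\ |\lambda|>R}|\ip{f}{\rho(\lambda)h}|^2\to0\qquad(R\to\infty),\]
uniformly over all $N$-separated $\Lambda$.
\end{lemma}
\noindent\textbf{Proof} Put $a(z)=\sup_{|y|\leq1}|\ip{f}{\rho(z+y)\varphi}|$ and $b(z)=|\ip{\varphi}{\rho(z)h}|$. Then $a\in L^1$ and $b\in L^2$. By \eqref{repro}, $|\ip{f}{\rho(\lambda)h}|\leq(a*b)(w)$ whenever $|w-\lambda|\leq1$. The sum is therefore $\lesssim_dN\int_{|w|>R-1}(a*b)^2$, and $a*b\in L^2$. \qed

\medskip
Following Beurling, we write $\Lambda_n\to\Gamma$ if the counting measures converge when tested against $C_c(\R^{2d})$. Equivalently, in each ball whose boundary misses $\Gamma$, the points of $\Lambda_n$ can eventually be matched with those of $\Gamma$, with displacements tending to zero. The $N$-separated families form a compact metrizable space in this topology.

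\begin{lemma}\label{limits}
Let $\Lambda_n\to\Gamma$. If every $\G(g,\Lambda_n)$ is an $(A,B)$-frame, then so is $\G(g,\Gamma)$. The same holds for $(A,B)$-Riesz sequences.
\end{lemma}
\noindent\textbf{Proof} All the families are $N$-separated with one $N$. For Schwartz $f$, Lemma \ref{tails} shows that the sums $\sum_{\lambda\in\Lambda_n}|\ip{f}{\rho(\lambda)g}|^2$ converge to the corresponding sum over $\Gamma$. This gives the frame inequalities on a dense subspace, and hence everywhere. The Riesz inequalities for finitely supported $c$ pass to the limit by strong continuity of $\rho$. \qed

\medskip
Now fix an $N$-separated $\Lambda$, and let $D$ be either $D^-(\Lambda)$ or $D^+(\Lambda)$. Choose balls $\Omega_n$, with radii tending to infinity, such that
\begin{equation}\label{balls}
\#(\Lambda\cap\Omega_n)/|\Omega_n|\to D.
\end{equation}
Let $\mathcal H=L^2(\R^d)\oplus\ell^2(\Lambda)$, and let $p$ and $q$ be the projections onto the first and second summands. We regard operators on or between the summands as operators on $\mathcal H$.

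\begin{prop}\label{trace}
There are a unital $C^*$-algebra $\Alg$ of operators on $\mathcal H$ and a positive linear functional $\tau$ on $\Alg$ such that:
\begin{enumerate}
\item $\Alg$ contains every $\rho(w)$, every bounded diagonal operator on $\ell^2(\Lambda)$, and every bounded $\An_h$ with $h\in L^2(\R^d)$;
\item $\tau(XY)=\tau(YX)$ for all $X,Y\in\Alg$;
\item $\tau(p)=1$ and $\tau(q)=D$.
\end{enumerate}
\end{prop}
\noindent\textbf{Proof} Let $\mu$ be Lebesgue measure plus counting measure on the disjoint union $\R^{2d}\sqcup\Lambda$. Distances between points of this union are measured in $\R^{2d}$. Put $e_x=\rho(x)\varphi$ for $x$ in the first part, and let $e_x$ be the standard basis vector of $\ell^2(\Lambda)$ for $x$ in the second. These are unit vectors, and by \eqref{repro} the map $F\mapsto(\ip{F}{e_x})_x$ is an isometry from $\mathcal H$ into $L^2(\mu)$. For a bounded operator $X$, define
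\[t_X(R)=\sup_x\Big(\int_{|y-x|>R}|\ip{Xe_x}{e_y}|^2\,d\mu(y)\Big)^{1/2}.\]
Let $\Alg$ consist of those $X$ for which $t_X(R)+t_{X^*}(R)\to0$ as $R\to\infty$. Since $t_X(R)$ is a seminorm bounded by $\|X\|$, this is a closed self-adjoint subspace.

The vector $Xe_x$ differs from $\int_{|y-x|\leq R}\ip{Xe_x}{e_y}e_y\,d\mu(y)$ by at most $t_X(R)$ in norm. The inequalities of Minkowski and Cauchy--Schwarz then give
\[t_{YX}(R+R')\leq\|Y\|\,t_X(R)+m(R)^{1/2}\|X\|\,t_Y(R'),\]
where $m(R)<\infty$ bounds the $\mu$-measure of closed balls of radius $R$. Letting $R'\to\infty$ and then $R\to\infty$, we see that $\Alg$ is an algebra.

Diagonal operators belong to $\Alg$ trivially, and $\rho(w)$ does by Gaussian decay. In particular $p,q\in\Alg$. For $X=\An_h$, we have $t_X(R)\to0$ by Lemma \ref{tails}, applied to $\varphi$ and the translates of $\Lambda$. We have $t_{X^*}(R)\to0$ because $z\mapsto\ip{h}{\rho(z)\varphi}$ is square integrable. This proves (1).

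Taking the limit along a fixed free ultrafilter, set
\[\tau(X)=\lim_n\frac1{|\Omega_n|}\int_{x\in\Omega_n}\ip{Xe_x}{e_x}\,d\mu(x).\]
This functional is positive and satisfies (3). To prove (2), write
\[\ip{XYe_x}{e_x}=\int\ip{Ye_x}{e_y}\ip{Xe_y}{e_x}\,d\mu(y).\]
The integral over $x,y\in\Omega_n$ is symmetric in $X$ and $Y$. The integral over $y\notin\Omega_n$ is at most $\|X\|\,t_Y(R)$ in modulus if $x\in\Omega_n$ is more than $R$ from the boundary. It is at most $\|X\|\|Y\|$ for the remaining $x\in\Omega_n$, which have measure $o(|\Omega_n|)$. Letting $n\to\infty$ and then $R\to\infty$ gives (2). \qed

\medskip
We close this section with the two outside results on which the construction depends.

\begin{theorem}[Marcus--Spielman--Srivastava]\label{paving}
Let $\{x_\lambda\}_{\lambda\in\Lambda}$ be a countable family in a Hilbert space, with Bessel bound $b$ and $\|x_\lambda\|\leq a$. For each $r\geq1$ there is a partition $\Lambda=\Lambda_1\cup\dots\cup\Lambda_r$ such that each subfamily has Bessel bound $(\sqrt{b/r}+a)^2$.
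\end{theorem}
This is \cite[Corollary 1.5]{mss} for finite tight frames. A finite family can be completed to a tight frame with bound $b$ by adding short vectors, and the countable case follows by compactness of $\{1,\dots,r\}^\Lambda$.

\begin{theorem}[Sudakov; see {\cite[Theorem 3.18]{lt}}]\label{sudakov}
There is an absolute $c_0>0$ with the following property. If $Y_0,\dots,Y_m$ are centered, jointly Gaussian real variables with $\E|Y_k-Y_l|^2\geq a^2$ for $k\neq l$, then $\E\max_kY_k\geq c_0a\sqrt{\log(m+1)}$.
\end{theorem}

\section{A substitute for the Zak transform}\label{zak}
We treat the two parts of Theorem \ref{mainthm} together. In the \emph{frame case}, a system is called \emph{good} if it is an $(A,B)$-frame, and $D=D^-(\Lambda)$. In the \emph{Riesz case}, it is called good if it is an $(A,B)$-Riesz sequence, and $D=D^+(\Lambda)$.

The first step is to find a shift of definite size that hardly moves $g$. Strong continuity would give such a shift with a size depending on $g$. The next lemma removes that dependence.

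\begin{lemma}\label{period}
Suppose $D\geq1/2$, and suppose $\G(g,\Lambda^\omega)$ is good for every perturbation with values in the segment $[0,u]$. Let $m=\lceil e^{C_1\kappa}\rceil$, where $C_1=3200/c_0^2$. Then there is $s\in[1/m,1]$ with
\[\|\rho(su)g-g\|\leq\sqrt A/20.\]
\end{lemma}
\noindent\textbf{Proof} Put $w_k=\rho(ku/m)g$ for $0\leq k\leq m$. Since $s\mapsto\rho(su)$ is a unitary group, if the lemma fails then $\|w_k-w_l\|>\sqrt A/20$ for all $k\neq l$. Given $f$, we may choose for each $\lambda$ the displacement $ku/m$ that maximizes the coefficient of $f$. The Bessel bound for this perturbation gives
\begin{equation}\label{maximal}
\sum_\lambda\max_k|\ip{f}{\rho(\lambda)w_k}|^2\leq B\|f\|^2\qquad(f\in L^2(\R^d)).
\end{equation}

We test this on a random function. With $\Omega_n$ as in \eqref{balls}, define $E_n$ by
\[\ip{E_nh}{h}=\int_{\Omega_n}|\ip{h}{\rho(z)\varphi}|^2\,dz.\]
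This is a positive operator of trace $|\Omega_n|$. Let $a_i$ be its eigenvalues and $f_i$ corresponding orthonormal eigenvectors. Put $f=\sum_i\sqrt{a_i}\,\zeta_if_i$, where the $\zeta_i$ are independent standard complex Gaussians. Then $\E\|f\|^2=|\Omega_n|$, and $\operatorname{Re}\ip fh$ has variance $\frac12\ip{E_nh}{h}$.

By \eqref{repro} there is $R_0$, independent of $n$, such that
\[\ip{E_n\rho(\lambda)w}{\rho(\lambda)w}\geq\tfrac12\|w\|^2\]
whenever $w$ is one of the differences $w_k-w_l$ and $\Ball(\lambda,R_0)\subset\Omega_n$. For such $\lambda$, Theorem \ref{sudakov} applies to $Y_k=\operatorname{Re}\ip{f}{\rho(\lambda)w_k}$ with $a=\sqrt A/40$. Hence
\[\E\max_k|\ip{f}{\rho(\lambda)w_k}|^2\geq\frac{c_0^2A}{1600}\log(m+1).\]
There are $(D+o(1))|\Omega_n|$ such points $\lambda$. Taking expectations in \eqref{maximal} and letting $n\to\infty$, we get $\log(m+1)\leq C_1\kappa$. This contradicts the choice of $m$. \qed

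\medskip
We now build the operator-valued function. Call a function on $[0,1]^2$ \emph{piecewise smooth} if it is continuous and is smooth on each closed cell of some rectangular grid.

\begin{prop}\label{construction}
Let $u,v\in\R^{2d}$, and put $U=\rho(u)$, $V=\rho(v)$ and $\theta=\sigma(u,v)$. Suppose that $\G(g,\Lambda^\omega)$ is good for every $\{0,u,v,u+v\}$-perturbation, and that
\begin{equation}\label{small}
\|Ug-g\|\leq\frac{\sqrt A}{20},\qquad\|Vg-g\|\leq\frac{\sqrt A}{20},\qquad2\pi|\theta|\leq\frac1{20\sqrt\kappa}.
\end{equation}
Put $r=\lceil4800\kappa\rceil$. There are a piecewise smooth map $T:[0,1]^2\to q\Alg p$ and a piecewise linear path $\Phi(t)$ of diagonal operators on $\ell^2(\Lambda)$ such that:
\begin{enumerate}
\item $T^*T\geq\frac A4p$ in the frame case, and $TT^*\geq\frac A4q$ in the Riesz case;
\item $\|\partial_sT\|\leq r\sqrt A$ and $\|\partial_tT\|\leq r\sqrt A$;
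\item $\Phi(0)=0$, $\Phi(1)=q$, $0\leq\Phi'\leq rq$, and
\begin{equation}\label{qp}
\begin{aligned}
T(1,t)&=e^{2\pi i\theta\Phi(t)}M_u\,T(0,t)\,U^*,\\
T(s,1)&=M_v\,T(s,0)\,V^*.
\end{aligned}
\end{equation}
\end{enumerate}
\end{prop}
\noindent\textbf{Proof} Let $h_1=Ug-g$, $h_2=Vg-g$ and $h_3=UVg-g$. Then $\|h_3\|\leq\sqrt A/10$. Constant perturbations are good, so $\|\An_{h_i}\|\leq2\sqrt B$ for each $i$. The vectors
\[x_\lambda=\big(\rho(\lambda)h_1,\rho(\lambda)h_2,\rho(\lambda)h_3\big)\in L^2(\R^d)^3\]
therefore have Bessel bound $12B$, and their norms are at most $\sqrt{6A}/20\leq\sqrt A/8$. Take the partition from Theorem \ref{paving}, and let $\chi_j$ be the projection of $\ell^2(\Lambda)$ onto $\ell^2(\Lambda_j)$. For all $i$ and $j$,
\begin{equation}\label{paved}
\|\chi_j\An_{h_i}\|\leq\sqrt{12B/r}+\sqrt A/8\leq\sqrt A/5.
\end{equation}

Next we interpolate between the four windows. For $0\leq s,t\leq1$, define
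\[G(s,t)=\big(1-s+se^{-2\pi i\theta t}U\big)\big(1-t+tV\big)g.\]
Since $UV=e^{2\pi i\theta}VU$, we have
\begin{equation}\label{qpG}
G(1,t)=e^{-2\pi i\theta t}UG(0,t),\qquad G(s,1)=VG(s,0).
\end{equation}
At the corners of the square, $G$ is a unimodular multiple of $\rho(w)g$ with $w\in\{0,u,v,u+v\}$. Expanding the product gives
\[G-g=b_0g+b_1h_1+b_2h_2+b_3h_3,\]
where
\begin{align*}
b_0&=s(e^{-2\pi i\theta t}-1),&b_1&=s(1-t)e^{-2\pi i\theta t},\\
b_2&=(1-s)t,&b_3&=st\,e^{-2\pi i\theta t}.
\end{align*}
The function $b_0$ and its first partial derivatives are bounded by $2\pi|\theta|$. Also $\sum_{i=1}^3|b_i|\leq1$ and $\sum_{i=1}^3|\partial b_i|\leq3$, where $\partial$ is either partial derivative. By \eqref{small}, $2\pi|\theta|\,\|\An_g\|\leq\sqrt A/20$. Together with \eqref{paved}, this yields
\begin{equation}\label{classbounds}
\|\chi_j\An_{G-g}\|\leq\sqrt A/4,\qquad\|\chi_j\An_{\partial G}\|\leq\sqrt A.
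\end{equation}

We move the classes one after another. Let $\ell_j(s)$ equal $0$ for $s\leq\frac{j-1}r$, equal $1$ for $s\geq\frac jr$, and be linear in between. Set
\[T(s,t)=\sum_{j=1}^r\chi_j\,\An_{G(\ell_j(s),\ell_j(t))},\qquad\Phi(t)=\sum_{j=1}^r\ell_j(t)\chi_j.\]
By Proposition \ref{trace}, $T$ is a piecewise smooth map into $q\Alg p$. Property (3) follows from \eqref{qpG} and \eqref{cov}.

On the cell $[\frac{j-1}r,\frac jr]\times[\frac{k-1}r,\frac kr]$, only the $j$-th term of $T$ depends on $s$, and only the $k$-th depends on $t$. Thus (2) follows from \eqref{classbounds}. On the same cell, every class other than $\Lambda_j$ and $\Lambda_k$ uses a corner value of $G$. Replace the windows on $\Lambda_j$ and $\Lambda_k$ by $g$, and call the resulting operator $T_0$. Up to unimodular factors, $T_0$ is the analysis operator of a $\{0,u,v,u+v\}$-perturbation. So $T_0$ (in the frame case) or $T_0^*$ (in the Riesz case) is bounded below by $\sqrt A$. By \eqref{classbounds}, $\|T-T_0\|\leq\sqrt A/2$, and (1) follows. \qed

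\section{The winding number argument}\label{winding}
An invertible function on the square has winding number zero along the boundary. For a function that is only left invertible, the winding number is controlled by the size of the cokernel.

\begin{lemma}\label{curvature}
Let $p_1,p_2\in\Alg$ be projections. Let $T:[0,1]^2\to p_2\Alg p_1$ be piecewise smooth, with $S=T^*T\geq ap_1$ for some $a>0$, and with $\|\partial_sT\|,\|\partial_tT\|\leq L$. Write $S^{-1}$ for the inverse in $p_1\Alg p_1$, and put $\beta=\tau(S^{-1}T^*\,dT)$. Then $P=TS^{-1}T^*$ is a projection with $P\leq p_2$ and $\tau(P)=\tau(p_1)$, and
\[\Big|\oint_{\partial[0,1]^2}\beta\,\Big|\leq\frac{2L^2}{a}\big(\tau(p_2)-\tau(p_1)\big).\]
\end{lemma}
\noindent\textbf{Proof} Clearly $P$ is a projection under $p_2$, and $\tau(P)=\tau(S^{-1}T^*T)=\tau(p_1)$. Put $Q=p_2-P$, and denote partial derivatives of $T$ by subscripts. On each cell,
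\[\partial_s\,\tau(S^{-1}T^*T_t)=\tau(S^{-1}T_s^*QT_t)-\tau(S^{-1}T^*T_sS^{-1}T^*T_t)+\tau(S^{-1}T^*T_{st}).\]
The last two terms are symmetric in $s$ and $t$, because $\tau$ is a trace. Hence
\[d\beta=\tau\big(Q(T_tS^{-1}T_s^*-T_sS^{-1}T_t^*)\big)\,ds\wedge dt.\]
For every $X\in\Alg$ we have $|\tau(QX)|=|\tau(QXQ)|\leq\|X\|\tau(Q)$. So the coefficient of $d\beta$ is at most $2L^2a^{-1}\tau(Q)$ in modulus. Apply Green's theorem on each cell and add. The interior edges cancel, since $T$ is continuous and its tangential derivatives therefore agree along them. \qed

\begin{prop}\label{key}
Under the hypotheses of Proposition \ref{construction}, let $\delta=D-1$ in the frame case and $\delta=1-D$ in the Riesz case. Then
\[\delta\geq10^{-8}\kappa^{-2}|\theta|.\]
\end{prop}
\noindent\textbf{Proof} In the frame case, apply Lemma \ref{curvature} to $T$ with $p_1=p$ and $p_2=q$. In the Riesz case, apply it to $T^*$ with $p_1=q$ and $p_2=p$. Either way $a=A/4$ and $L=r\sqrt A$. We obtain $\delta\geq0$ and
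\begin{equation}\label{upper}
\Big|\oint\beta\,\Big|\leq8r^2\delta.
\end{equation}

We now compute the same integral from \eqref{qp}. Multiplying $T$ on either side by constant unitaries does not change $\beta$, so the top and bottom edges cancel. For the other two edges, write $\beta=\beta_1\,ds+\beta_2\,dt$ and $Y(t)=e^{2\pi i\theta\Phi(t)}M_u$. This is a diagonal unitary on $\ell^2(\Lambda)$, with $Y^*Y'=2\pi i\theta\Phi'$.

In the frame case, differentiating $T(1,t)=Y(t)T(0,t)U^*$ gives
\[\beta_2(1,t)-\beta_2(0,t)=\tau(S^{-1}T^*Y^*Y'T)=2\pi i\theta\,\tau(P\Phi'),\]
with $S$, $T$ and $P$ evaluated at $(0,t)$. Since $0\leq\Phi'\leq rq$ and $\tau(q-P)=\delta$, we have $\tau(P\Phi')\geq\tau(\Phi')-r\delta$. Moreover $\int_0^1\tau(\Phi')\,dt=\tau(q)\geq1$. Thus
\begin{equation}\label{lower}
\Big|\oint\beta\,\Big|\geq2\pi|\theta|(1-r\delta).
\end{equation}

In the Riesz case, $\beta=\tau\big((TT^*)^{-1}T\,dT^*\big)$, and the same differentiation gives
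\[\beta_2(1,t)-\beta_2(0,t)=\tau\big(Y(Y')^*\big)=-2\pi i\theta\,\tau(\Phi').\]
Then $|\oint\beta|=2\pi|\theta|(1-\delta)$, so \eqref{lower} holds again.

Comparing \eqref{upper} with \eqref{lower}, we find
\[2\pi|\theta|\leq(8r^2+2\pi|\theta|r)\,\delta\leq9r^2\delta.\]
Since $r\leq4801\kappa$, the proposition follows. \qed

\medskip
We can now prove Theorem \ref{mainthm}. If $\sigma(u,v)=0$, it is the density theorem, so assume $\sigma_0=\min\{1,|\sigma(u,v)|\}>0$. We may also assume $D\geq1/2$. In the frame case this is automatic, and in the Riesz case \eqref{gap2} is otherwise trivial for $C\geq1$. Shortening $u$ if necessary, we arrange that
\[\frac{\sigma_0}{40\pi\sqrt\kappa}\leq|\sigma(u,v)|\leq\frac1{40\pi\sqrt\kappa}.\]
Lemma \ref{period}, applied to $u$ and to $v$, provides $s,t\in[1/m,1]$ such that the pair $su$, $tv$ satisfies \eqref{small}. The points $0$, $su$, $tv$ and $su+tv$ lie in $K(u,v)$, so Proposition \ref{key} applies to this pair. It gives
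\[\delta\geq\frac{10^{-8}}{\kappa^2}\cdot\frac{\sigma_0}{40\pi\sqrt\kappa\,m^2}.\]
As $m\leq2e^{C_1\kappa}$ and $\kappa\geq1$, the right side is at least $e^{-C\kappa}\sigma_0$ for an absolute constant $C$. \qed

\section{Random perturbations and sharpness}\label{random}
A single random perturbation contains approximate copies of all finite patterns of displacements. To exploit this, we need a configuration that recurs in $\Lambda$ and has the right density. We find one by averaging over translates; compare \cite{er}.

\begin{lemma}\label{recurrent}
Let $\Lambda$ be $N$-separated. There are a family $\Gamma$ and points $x_n$ with $|x_n|\to\infty$ such that $\Lambda-x_n\to\Gamma$ and $D^-(\Gamma)\leq D^-(\Lambda)$. The same is true with the last condition replaced by $D^+(\Gamma)\geq D^+(\Lambda)$.
\end{lemma}
\noindent\textbf{Proof} Let $D=D^-(\Lambda)$, and take $\Omega_n$ as in \eqref{balls}. Let $\nu_n$ be the law of $\Lambda-x$ when $x$ is uniform in $\Omega_n$. These are probability measures on a compact metrizable space, so we may assume that $\nu_n\to\nu$ weakly. For $\psi\in C_c(\R^{2d})$,
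\[\int\sum_{\gamma\in\Gamma}\psi(\gamma)\,d\nu(\Gamma)=\lim_n\frac1{|\Omega_n|}\int_{\Omega_n}\sum_{\lambda\in\Lambda}\psi(\lambda-x)\,dx=D\int\psi.\]
Therefore the uniformly bounded functions
\[a_k(\Gamma)=\#(\Gamma\cap\Ball(0,k))/|\Ball(0,k)|,\qquad k=1,2,\dots,\]
all have mean $D$. By Fatou's lemma, some $\Gamma$ in the support of $\nu$ has $\liminf_ka_k(\Gamma)\leq D$, and so $D^-(\Gamma)\leq D$.

If $O$ is an open neighborhood of $\Gamma$, then $\liminf_n\nu_n(O)\geq\nu(O)>0$. Hence $\{x:\Lambda-x\in O\}$ has infinite measure and is unbounded. This produces the points $x_n$. For the second assertion, take $D=D^+(\Lambda)$ and use the reverse Fatou lemma. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{randomthm}} If $\Lambda$ is not $N$-separated for any $N$, then neither is $\Lambda^\omega$, and it carries no frame or Riesz sequence. Otherwise take either of the families $\Gamma$ from Lemma \ref{recurrent}, and write $K=K(u,v)$. We claim that almost surely \emph{every} $K$-perturbation of $\Gamma$ is a limit of translates of $\Lambda^\omega$.

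Choose radii $R_j\to\infty$ such that the spheres of these radii miss $\Gamma$, and put $\Gamma_j=\Gamma\cap\Ball(0,R_j)$. Choose finite $\frac1j$-nets $K_j\subset K$. For each $j$ there are infinitely many disjoint balls $\Ball(x_n,R_j)$ in which the points $\lambda$ of $\Lambda$ can be matched with the points $\gamma$ of $\Gamma_j$ so that $|\lambda-x_n-\gamma|<1/j$.

Fix a map $a:\Gamma_j\to K_j$. For each of these balls, consider the event that $|\omega_\lambda-a(\gamma)|<1/j$ for all matched pairs. These events are independent and have the same positive probability, so almost surely one of them occurs. There are only countably many pairs $(j,a)$, so almost surely this happens for all of them.

Now let $\omega':\Gamma\to K$ be arbitrary. For each $j$, approximate $\omega'$ on $\Gamma_j$ within $1/j$ by a map into $K_j$, and let $y_j$ be the center of a ball in which the corresponding event occurs. The matched points of $\Lambda^\omega-y_j$ and $\Gamma^{\omega'}$ are within $3/j$ of each other. All other points of both families lie outside $\Ball(0,R_j-b)$, where $b$ bounds the displacements. Thus $\Lambda^\omega-y_j\to\Gamma^{\omega'}$, which proves the claim.

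The event in the claim does not involve a window. Suppose it occurs, and that $\G(g,\Lambda^\omega)$ is an $(A,B)$-frame. By Lemma \ref{limits}, $g$ generates an $(A,B)$-frame on every $K$-perturbation of $\Gamma$. Theorem \ref{mainthm} gives \eqref{gap1} for $\Gamma$, and hence for $\Lambda$, since $D^-(\Gamma)\leq D^-(\Lambda)$. The Riesz case is the same, with the other choice of $\Gamma$. Finally, \eqref{gap1} and \eqref{gap2} cannot both hold. \qed

\medskip
Corollary \ref{gausscor} follows at once, because $\Lambda^\omega$ is uniformly discrete and has the same densities as $\Lambda$.

We turn to the positive results. Errors of size at most $\varepsilon\leq1$ include a parallelogram of symplectic area $\varepsilon^2/2$, so Theorem \ref{mainthm} gives a gap of order $\varepsilon^2$. The following example shows that this order is attained. Its proof is a standard Sobolev estimate of the kind used in \cite{fs}.

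\begin{prop}\label{sharp}
For all sufficiently small $\varepsilon>0$ there are a window $g$ and lattices $\Lambda_+,\Lambda_-\subset\R^{2d}$ with $|D^\pm(\Lambda_\pm)-1|\lesssim_d\varepsilon^2$, with the following property. The window generates a frame on every $\Ball(0,\varepsilon)$-perturbation of $\Lambda_+$, and a Riesz sequence on every $\Ball(0,\varepsilon)$-perturbation of $\Lambda_-$. The bounds are $A=2^{-d-2}$ and $B=2^{d+2}$.
\end{prop}
\noindent\textbf{Proof} Let $0<\delta\leq1/4$ and $a=1-2\delta$. Choose a smooth $\gamma$ supported in $[0,1]$, with $0\leq\gamma\leq1$, $\gamma=1$ on $[\delta,1-\delta]$ and $|\gamma'|\leq2/\delta$. Let $g=\gamma\otimes\dots\otimes\gamma$, and put
\[\Lambda_+=a\Z^d\times\Z^d,\qquad\Lambda_-=\Z^d\times a^{-1}\Z^d.\]
These lattices have densities $a^{-d}$ and $a^d$. Parseval's identity for Fourier series gives three facts. First, $\G(g,\Lambda_+)$ is a $(1,2^d)$-frame. Second, $\G(g,\Lambda_-)$ is a $(2^{-d},2^d)$-Riesz sequence. Third, on either lattice $\|\An_h\|\leq2^{d/2}\|h\|_\infty$ for every $h$ supported in a translate of the unit cube.

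For $z=(x,\xi)$, put $g_z(t)=e^{2\pi i\xi\cdot t}g(t-x)$ and $F_\lambda(z)=\ip{f}{\rho(\lambda)g_z}$. Let $K=[-c\delta,c\delta]^d\times[-c,c]^d$, with $c<1$. The fundamental theorem of calculus, applied in each variable, gives
\[\sup_{z\in K}|F_\lambda(z)-F_\lambda(0)|\leq\sum_{I\neq\emptyset}\int_{K_I}|\partial_IF_\lambda|.\]
Here $I$ runs over the subsets of the $2d$ coordinates, $\partial_I$ differentiates once in each coordinate of $I$, and $K_I$ is the section of $K$ on which the other coordinates vanish.

If $I$ contains $k$ time and $l$ frequency coordinates, then $|K_I|=(2c\delta)^k(2c)^l$ and $\|\partial_Ig_z\|_\infty\leq(2/\delta)^k(4\pi)^l$. We take $\ell^2(\Lambda_\pm)$ norms and use Minkowski's inequality. It follows that any $K$-perturbation changes the analysis operator, up to unimodular factors, by at most
\begin{equation}\label{perturb}
2^{d/2}\big((1+4c)^d(1+8\pi c)^d-1\big)
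\end{equation}
in norm. Choose $c=c(d)$ so that this is at most $2^{-d/2-1}$. The stated bounds then hold for all $K$-perturbations.

A unitary dilation of $L^2(\R^d)$ acts on phase space by $(x,\xi)\mapsto(\delta^{-1/2}x,\delta^{1/2}\xi)$. It preserves densities and maps $K$ onto $[-c\sqrt\delta,c\sqrt\delta]^{2d}$. It remains to take $\delta=\varepsilon^2/c^2$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{kadeccor}} If $\sigma$ does not vanish on $W\times W$, choose arbitrarily short $u,v\in W$ with $\sigma(u,v)\neq0$. Then apply Theorem \ref{randomthm} with the uniform law on $K(u,v)$.

If $\sigma$ vanishes on $W\times W$, a linear symplectic map takes $W$ into $\{0\}\times\R^d$. This map is implemented by a unitary operator on $L^2(\R^d)$ (see \cite{fol}), so we may assume $W\subset\{0\}\times\R^d$. Take the orthonormal basis $\G(\mathbf 1_{[0,1]^d},\Z^{2d})$. The proof of \eqref{perturb}, using only the frequency variables, shows that small $W$-perturbations change its analysis operator by less than $1$ in norm. They therefore give Riesz bases. \qed

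\section{Remarks}
\begin{enumerate}
\item Stability does not imply regularity. Let $\chi=\mathbf 1_{[0,1]}$. We claim that $\G(\chi,\Lambda)$ has Bessel bound $O(N)$ for every $N$-separated $\Lambda\subset\R^2$. Put $f_j(t)=f(t+j)\mathbf 1_{[0,2]}(t)$ and
\[Hf_j(\xi)=\sup_{y>0}\Big|\int_0^yf_j(t)e^{-2\pi i\xi t}\,dt\Big|.\]
For $z\in[j,j+1]\times[k,k+1]$, the fundamental theorem of calculus in $\xi$ gives
\[|\ip{f}{\rho(z)\chi}|\leq2\int_k^{k+1}\big(Hf_j+2\pi H(tf_j)\big)\,d\xi.\]
The Carleson--Hunt theorem says that $H$ is bounded on $L^2$, and the claim follows by summing squares. Consequently, if $\Lambda$ is uniformly discrete with $D^-(\Lambda)>1$, then $\varphi+\eta\chi$ generates a stable frame for small $\eta\neq0$. This window is discontinuous and lies in neither $M^1$ nor $H^{1/2}$. In the other direction, we do not claim that the hypotheses of Theorem \ref{gautamthm} imply stability, so that theorem is not a formal consequence of ours.

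\item Some sets of density one carry no Gabor frame for simple reasons. For instance, a frame on $\Z^2\setminus\{0\}$ would give a frame on $\Z^2$ by Lemma \ref{limits}. That frame would be a Riesz basis, from which no element can be removed. The content of Theorem \ref{randomthm} is that sets carrying no frame occur arbitrarily close to every set of density one, with no point added or deleted, and that they are typical there.

\item For a fixed window and $D^-(\Lambda)=1$, the destructive perturbation can be made to tend to zero at infinity. Take $\Gamma$ from Lemma \ref{recurrent}. For each $j$, Theorem \ref{mainthm} gives a perturbation of $\Gamma$ of size at most $1/j$ on which $g$ does not generate a $(1/j,j)$-frame. By Lemma \ref{limits}, the same failure occurs on every family that is close to it on a sufficiently large ball. Copy these patterns into disjoint, widely separated balls of $\Lambda$, and leave the other points fixed.

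\item The exponential dependence on $B/A$ comes only from Lemma \ref{period}; the bound in Proposition \ref{key} is polynomial. We do not know the optimal dependence.

\item For $d\geq2$, certain rational lattices of density greater than one carry no frame with a window in $M^1$ \cite{dlt}, \cite{cp}. The obstruction there comes from higher Chern classes. We leave open whether these lattices carry stable frames with rough windows.
\end{enumerate}

\end{document}
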